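\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{microtype}
\usepackage{hyperref}
\hypersetup{hidelinks}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{4-manifold topology and disks in capped gropes}
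\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We solve the $\pi_1$-null disk problem for every capped grope over its own fundamental group: a $\pi_1$-null disk exists if and only if the grope can be surgered along disjoint embedded caps. Thus a capped grope containing a topological disk contains a smooth one. Disk embedding is shown to fail for a single disk with one double point and a framed geometric dual. These results follow from a necessary and sufficient condition, in terms of Milnor groups, for loops at the vertices of a plumbing of $4$-balls to bound $\pi_1$-null disks.
\end{abstract}
\maketitle

\section{Introduction}

The fundamental group enters the proof of the disk embedding theorem \cite{F0,FQ,BKKPR} through one question. Given a capped grope and a homomorphism from its fundamental group to a group $\pi$, does its thickening contain a disk whose double point loops are trivial in $\pi$? The group is called good if this is always so for gropes of height at least $3/2$. Elementary amenable groups \cite{F1}, groups of subexponential growth \cite{FT,KQ} and groups of finite collision rank \cite{K} are good. Amenable groups are the subject of \cite{Am}, which also gives a sufficient condition for solving an individual problem over any group. The hardest case of the question is the identity homomorphism, whose target is free. Freedman conjectured in \cite{F1} that nonabelian free groups are not good, and proofs were recently given in the preprints \cite{O1,O2} of OpenAI. They exclude specially designed configurations, with at least five plumbings and a large family of triple commutators of conjugated meridians. They do not determine which capped gropes contain disks.

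We answer this question for all capped gropes. The answer is the strongest possible form of Freedman's conjecture: a disk exists only when there is an obvious one.

\begin{theorem}\label{thm:grope}
Let $G^c$ be a properly immersed disk-like capped grope, of any height and genus and not necessarily symmetric. Let $N$ be its oriented thickening and $\gamma\subset\partial N$ its attaching curve. The following are equivalent.
\begin{enumerate}
\item $\gamma$ bounds an immersed disk in $N$ whose double point loops are trivial in $\pi_1N$.
\item $\gamma$ bounds a topologically embedded disk in $N$.
\item $\gamma$ bounds a smoothly embedded disk in $N$, inducing the given framing.
\item $G^c$ can be surgered along a set of pairwise disjoint embedded caps.
\end{enumerate}
\end{theorem}

No framing is prescribed in (1) or (2), and the disk in (2) need not be locally flat. Condition (4) is combinatorial; it is spelled out in Section~\ref{sec:gropes}. It fails, for example, whenever every cap has a self-intersection. So the grope of height $3/2$ with genus one stages and one double point in each of its three caps is a counterexample to the $\pi_1$-null disk lemma.

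\begin{corollary}\label{cor:det}
There is a compact oriented smooth $4$-manifold $M$ containing a properly immersed disk $f$ with one double point, and a framed immersed sphere $g$ meeting $f$ in exactly one point, with $\lambda(g,g)=0$ and $\mu(g)=0$, such that $\partial f$ bounds no embedded disk in $M$.
\end{corollary}

\begin{corollary}\label{cor:np}
Deciding whether a capped grope satisfies the conditions of Theorem~\ref{thm:grope} is NP-complete.
\end{corollary}

The thickening of a capped grope is a $4$-ball with self-plumbings, and Theorem~\ref{thm:grope} is a special case of a result about arbitrary words in the meridians of such plumbings. The terms are defined in Section~\ref{sec:plumbing}. Briefly, a null system is a family of singular disks which are $\pi_1$-null and are disjoint for distinct balls, and a selection is a choice of one sheet at each plumbing.

\begin{theorem}\label{thm:main}
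Let $N$ be a plumbing of $4$-balls along a finite connected graph, and let $\{\gamma_i\}$ be a finite family of loops at its vertices. The loops bound a null system if and only if there is a selection for which every $\gamma_i$ is trivial in the Milnor group of the selected meridians.
\end{theorem}

Sufficiency is an application of finger moves, as in \cite{C,FT2}. For necessity one has to extract a selection from an arbitrary null system. We follow the scheme of \cite{O1,O2}. The manifold is cut along $3$-manifolds missing the disks, these are assigned Chern--Simons potentials, and the potentials are made algebraic and reduced modulo a prime. One then studies their Koszul complexes, truncated by $p$th powers, together with the exterior derivative. These ideas, and the identities of Proposition~\ref{prop:four}, are due to those papers. We prove the versions needed here, so none of their results is assumed.

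The new ingredient is a filtration. Homology classes of a cut are weighted according to how far they must travel in the universal cover before they die. With these weights the Koszul class of a vertex is a tensor product, up to terms of higher weight. This makes it possible to choose a sheet at each plumbing separately, and to combine the choices at a vertex. The choice plays the role of a topological arbiter in the sense of \cite{FK}; compare also the use of games on the edges of a tree in \cite{Ma}. Equivariance under $\SL_n$ replaces the auxiliary conjugates of \cite{O1,O2}, and a square-zero condition accounts for the Milnor relations.

Our results concern disks which are null in $\pi_1N$ itself. They do not give a criterion for a homomorphism $\pi_1N\to\pi$ with nontrivial kernel.

Section~\ref{sec:plumbing} contains the definitions and the proof of sufficiency. Theorem~\ref{thm:grope} and its corollaries are deduced from Theorem~\ref{thm:main} in Section~\ref{sec:gropes}. Necessity is proved in the last three sections, which construct in turn the cuts, the potentials and the selection.

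\section{Plumbings and selections}\label{sec:plumbing}

Let $\Gamma$ be a finite connected graph, possibly with loops and multiple edges. Each edge consists of two half-edges $h,\bar h$. For every vertex $v$ take an oriented $4$-ball $B_v$ with a standard family of disjoint, unknotted, properly embedded disks $c_h$, indexed by the half-edges at $v$. Let $Q_h=c_h\times D^2$ be disjoint tubular neighborhoods. The \emph{plumbing} $N$ is obtained by identifying each $Q_h$ with $Q_{\bar h}$ by an orientation-preserving map interchanging the factors. It is homotopy equivalent to $\Gamma$. Its universal cover $\widetilde N$ is a plumbing along the tree $\widetilde\Gamma$.

Let $E_v\subset\partial B_v$ be the exterior of the unlink $\bigcup\partial c_h$. Its fundamental group is freely generated by based meridians $x_h$, and the longitudes $l_h$ bound disks in $E_v$. The boundary of $N$ is the union of the $E_v$ along one torus $T_e$ for each edge $e=\{h,\bar h\}$. On this torus $x_h=\pm l_{\bar h}$ and $x_{\bar h}=\pm l_h$. A \emph{loop at $v$} is a loop in the interior of $E_v$. It determines a word in the $x_h$, up to conjugacy.

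\begin{definition}\label{def:null}
Let $\{\gamma_i\}$ be a finite family of loops at vertices, and let $D_i\colon D^2\to N$ be continuous maps with $\partial D_i=\gamma_i$. For a vertex $\tilde v$ of $\widetilde\Gamma$, let $\Delta_{\tilde v}\subset\widetilde N$ be the union of those lifts of the $D_i$ whose boundaries lie in $E_{\tilde v}$. The maps form a \emph{null system} if the sets $\Delta_{\tilde v}$ are pairwise disjoint.
\end{definition}

For a single generically immersed disk, this says that its double point loops are trivial in $\pi_1N$.

\begin{definition}
A \emph{selection} is a set $S$ containing exactly one half-edge of each edge. The \emph{Milnor group of the selected meridians} at $v$, denoted $M_S(v)$, is the quotient of $\pi_1E_v$ by the relations
\[
 x_h=1\quad(h\notin S),\qquad [x_h,\,g x_h g^{-1}]=1\quad(h\in S,\ g\in\pi_1E_v).
\]
\end{definition}

The \emph{reduced Magnus expansion} sends $x_h$ to $1+X_h$, in the ring of noncommutative integer polynomials modulo the monomials with a repeated variable. It is injective on the free Milnor group $M_S(v)$ \cite{Mi,HL}. For a word $w$ and a set $J$ of half-edges, let $w_J$ be obtained by deleting the letters outside $J$.

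\begin{lemma}\label{lem:magnus}
If $w\ne1$ in $M_S(v)$, there is a nonempty set $J\subseteq S$ of half-edges at $v$ such that the reduced Magnus expansion of $w_J$ is $1+P$, where $P\neq0$ and every monomial of $P$ contains each $X_h$, $h\in J$, exactly once.
\end{lemma}

\begin{proof}
Take a shortest nonconstant monomial occurring in the expansion of $w_S$, and let $J$ be its set of indices.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem~\ref{thm:main}]
The fundamental group of $B_v\setminus\bigcup_{h\in S}c_h$ is free on the selected meridians. A finger move of $c_h$ through itself adds a relation $[x_h,gx_hg^{-1}]$, where $g$ is determined by the guiding arc \cite{C}. Only finitely many such relations are needed to kill the $\gamma_i$. Hence there are pairwise disjoint immersed disks $c_h'\subset B_v$, $h\in S$, with $\partial c'_h=\partial c_h$, in whose complement the loops at $v$ bound proper singular disks. The guiding arcs, and so the disks $c'_h$, can be taken to miss every $Q_{h'}$ with $h'\notin S$.

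Arrange that the singular disks meet each $Q_{\bar h}$, $h\in S$, in fibers $\{\mathrm{pt}\}\times D^2$. In $N$ such a fiber is a parallel copy of $c_h$. Replace it by an annulus in the solid torus $\partial c_h\times D^2$, running to $\partial c_h$, followed by $c'_h$. In $\widetilde N$, the disks of a vertex now enter a neighboring ball across a selected half-edge $h$ of that ball only along $(\partial c_h\times D^2)\cup c_h'$. These sets are pairwise disjoint, and they miss the remaining parts of the disks of that ball. The result is a null system.
\end{proof}

\section{Application to capped gropes}\label{sec:gropes}

We use the conventions of \cite{FQ,BKKPR}. A disk-like capped grope is built from a base surface with boundary $\gamma$. Each surface stage has a symplectic basis of curves, and each basis curve bounds either another stage or a cap. Properly immersed means that all double points are among the caps.

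Given a set $\mathcal C$ of caps, call a cap \emph{reducible} if it belongs to $\mathcal C$. Call a surface stage reducible if, in each of its dual pairs of curves, at least one curve bounds a reducible cap or stage. We say that $G^c$ \emph{can be surgered along $\mathcal C$} if its base is reducible.

Before the double points are introduced, the untwisted thickening is a $4$-ball $B$. The normal disks to the caps at the preimages of the double points form a standard family $\{c_h\}$ in $B$. Thus $N$ is a plumbing with one vertex, whose half-edges are the sheets at the double points. The curve $\gamma$ is a loop at this vertex.

\begin{proof}[Proof of Theorem~\ref{thm:grope}]
If (4) holds, surger the reducible stages from the top down, using parallel copies. This gives the disk in (3). Clearly (3) implies (1) and (2). A disk as in (1) or (2) is a null system, so it remains to deduce (4) from the existence of a null system.

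Let $S$ be the selection given by Theorem~\ref{thm:main}, and let $\mathcal C$ consist of the caps containing no selected sheet. These caps are embedded and pairwise disjoint, since each double point has a selected sheet. Suppose the base is not reducible. Choose in it a dual pair with neither side reducible, and repeat this choice in each stage that is reached. In each cap that is reached, choose one selected sheet. Let $J$ be the set of chosen sheets.

The grope with punctured caps lies in $B\setminus\bigcup c_h$, whose fundamental group is that of the unlink exterior. We may therefore read the word $w$ of $\gamma$ from the grope. The boundary of a cap is a product of conjugates of the $x_h^{\pm1}$ for its sheets, and the boundary of a stage is the product of the commutators of its dual pairs. It follows that $w_J$ is an iterated commutator, with conjugations inserted, in which each $x_h^{\pm1}$, $h\in J$, is an entry exactly once. Its reduced Magnus expansion is $1\pm P$, where $P$ is the corresponding iterated bracket of distinct variables. Since $P\ne0$, the word $w$ is nontrivial in the Milnor group of $S$. This is a contradiction.
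\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:det}]
Let the base $\Sigma$ have genus one, with a cap $f$ on one basis curve and a genus one stage $\Sigma'$ on the other curve $b$. Let $f',f''$ be the caps of $\Sigma'$. Give each cap one self-intersection, with no other double points. Let $M$ be the exterior of $\Sigma$ in $N$, and truncate $f$ to $M$.

Surgery on $\Sigma'$ along $f'$ gives a framed immersed disk $F$ disjoint from $f$. Its two copies of $f'$ have opposite orientations. They have the same group element in $\pi_1M$, because $f''$ lies in $M$. So the self-intersections of $F$ cancel over $\Z[\pi_1M]$. Let $g$ be the normal circle bundle of $\Sigma$ over $b$, surgered along two parallel copies of $F$. This is the usual transverse sphere \cite[Chapter 2]{FQ}. It is framed, meets $f$ once, and has $\lambda(g,g)=0$ and $\mu(g)=0$.

An embedded disk in $M$ bounded by $\partial f$, extended to $\Sigma$ by an annulus, would form with $\Sigma$ an embedded $2$-complex in which $\gamma$ is null-homotopic. The fundamental group of this complex maps trivially to $\pi_1N$, so its lifts to $\widetilde N$ are disjoint. A generic approximation of the null-homotopy would satisfy condition (1) of Theorem~\ref{thm:grope}, whereas (4) fails.
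\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:np}]
The input is the tree of stages and caps, together with the list of double points. A set $\mathcal C$ as in (4) is a certificate. Given an instance of 3-SAT, give the base one dual pair for each variable, with two caps labeled by the two truth values. Give it also one pair for each clause, carrying a cap and a capped genus one stage, and label these three caps by the literals of the clause. Let the cap of each literal meet, in one point, the cap of the truth value that falsifies it. Then (4) holds exactly when the instance is satisfiable.
\end{proof}

\section{Cuts and their homology}\label{sec:cuts}

From now on the loops $\gamma_i$ bound a null system. We assume that $\Gamma$ has an edge, since otherwise there is nothing to prove. Homology in this section has rational coefficients.

\begin{lemma}\label{lem:walls}
There are disjoint, connected, smooth, two-sided $3$-manifolds $V_e\subset N$ with $\partial V_e=T_e$ which cut $N$ into connected pieces $X_v\supset E_v$, one for each vertex. Each piece lifts to $\widetilde N$, where the pieces are arranged along $\widetilde\Gamma$. The loops $\gamma_i$ at $v$ are null-homotopic in $X_v$.
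\end{lemma}

\begin{proof}
Using a collar and a small perturbation, make the disks smooth and proper. Map $\partial\widetilde N$ to $\widetilde\Gamma$ by projecting thin collars of the tori to the edges and the rest to the vertices. Send each $\Delta_{\tilde v}$ to $\tilde v$. Since the tree is contractible, this extends to an equivariant map on $\widetilde N$, which we make transverse to the midpoints of the edges. Let $V_e$ be the component of the preimage of a midpoint that contains $T_e$.

Each lift of $V_e$ separates the simply connected manifold $\widetilde N$, so the dual graph of these lifts is a tree. The natural map from $\widetilde\Gamma$ to this tree is bijective on edges, and is therefore an isomorphism. Finally, the disks miss the cuts.
\end{proof}

Fix a lift of an edge $e=\{h,\bar h\}$. The cut $V_e$ separates $\widetilde N$ into $A_h$ and $A_{\bar h}$, where $A_h$ contains the piece at the vertex of $h$. For $t\geq1$ let $A_h^t\subset A_h$ be the union of the pieces at distance less than $t$ from that vertex, and put $A_h^0=V_e$. Define
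\[
 O_h^t=\ker\bigl(H_1V_e\to H_1A_h^t\bigr),\qquad O_h=\bigcup_tO_h^t .
\]

\begin{lemma}\label{lem:homology}
These subspaces have the following properties.
\begin{enumerate}
\item $H_1V_e=O_h\oplus O_{\bar h}$.
\item At each vertex, $\bigoplus_{h\text{ at }v}O_{\bar h}\to H_1X_v$ is an isomorphism.
\item For $h$ at $v$, the image of $O_h^t$ in $H_1X_v$ lies in that of $\bigoplus_{h'\text{ at }v}O_{\bar h'}^{t-1}$.
\item Exactly one of the longitudes $l_h,l_{\bar h}$ vanishes in $H_1V_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\widetilde N$ is contractible, the Mayer--Vietoris sequence gives isomorphisms
\[
 H_1V_e\cong H_1A_h\oplus H_1A_{\bar h},\qquad
 \bigoplus_{h\text{ at }v}H_1V_{e(h)}\cong H_1X_v\oplus\bigoplus_{h\text{ at }v}H_1A_{\bar h}.
\]
These prove (1) and (2). For (3), use the sequence for $A_h^t=X_v\cup\bigcup_{h'\ne h}A^{t-1}_{\bar h'}$. The longitudes lie in $O^1_h$ and $O^1_{\bar h}$, respectively. They span the image of $H_1T_e$, which is a line by duality. Now (4) follows from (1).
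\end{proof}

When an edge is fixed, we denote its half-edges by $+$ and $-$, so that $l_+=0$ in $H_1V_e$. Then $x_+=\pm l_-$ is a nonzero element of $O_-^1$. Choose loops in $V_e$, based on $T_e$ and including $x_+$, which form bases of $O_+$ and $O_-$ adapted to the filtrations. The \emph{time} of a basis loop is the least $t$ for which it lies in $O^t_\pm$. Give the basis loops of all the edges \emph{weights} in the interval $(1,2)$, linearly independent over $\Q$, so that loops of smaller time have larger weight.

Let $Y_h$ be the closed manifold obtained from $V_e$ by Dehn filling along $l_h$. The basis loops form a basis of $H_1Y_+$. With $x_+$ omitted, they form a basis of $H_1Y_-$. A basis loop of $Y_h$ is an \emph{output} if it lies in $O_h$ and an \emph{input} if it lies in $O_{\bar h}$. Thus $x_+$ is an input of $Y_+$, and every other basis loop is an output of exactly one of $Y_+,Y_-$.

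We will use two kinds of $4$-manifolds.

\emph{Vertex manifolds.} The unlink exterior $E_v$ is a connected sum of solid tori. Attach $3$-handles to $X_v$ along the sum spheres. The result $\widehat X_v$ has the same fundamental group, and its boundary is $\bigsqcup_{h\text{ at }v}Y_h$; this orients the $Y_h$. Its intersection form is zero, since $X_v$ embeds in $\widetilde N$. By Lemma~\ref{lem:homology}, the inputs form a basis of $H_1\widehat X_v$, and each output is a linear combination of inputs of larger weight.

\emph{Edge manifolds.} The two fillings of $V_e$ are related by integral surgery on the core of the solid torus in $Y_+$, which is homotopic to $x_+$. The trace $C_e$ has oriented boundary $Y_+\sqcup Y_-$. Its fundamental group is obtained from $\pi_1Y_\pm$ by killing $x_\pm$. Since $x_+\neq0$ in $H_1Y_+$, the map $H_2Y_+\to H_2C_e$ is onto, so the intersection form is zero. The basis loops of $Y_+$ other than $x_+$ form a basis of $H_1C_e$.

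\section{Chern--Simons potentials}\label{sec:potentials}

Fix an integer $n$ greater than every valence of $\Gamma$, and put $G=\SL_n(\C)$, $\fg=\mathfrak{sl}_n(\C)$. We write $\fm$ for the maximal ideal of a power series ring, and $(\nabla W)$ for the ideal generated by the partial derivatives of $W$.

\subsection{Formal connections}

Let $L$ be a compact connected smooth manifold with based loops forming a basis of $H_1(L;\Q)$. The traceless parts of their holonomies are functions $z$ on the scheme $\Hom(\pi_1L,G)$, with one block of $\dim\fg$ coordinates for each loop. They are coordinates on the Zariski tangent space at the trivial representation. The completed local ring there is consequently
\[
 \C[[z]]/I_L,\qquad I_L\subseteq\fm^2 .
\]
Representations congruent to $1$ modulo $\fm$ correspond to flat connections on the trivial bundle with coefficients in $\fm$, up to based gauge equivalence \cite{GM}. Lifting coefficients gives a $\fg$-valued $1$-form $A(z)$, with $A(0)=0$, which modulo $I_L$ is flat and has the universal holonomy. Call it a \emph{universal connection}. All gauge transformations below are congruent to $1$ modulo $\fm$. They are exponentials, so they lift through surjections of coefficient rings.

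\begin{lemma}\label{lem:curvature}
Let $\kappa_1,\ldots,\kappa_r$ be minimal generators of $I=I_L$, and write the curvature of $A$ as $F=\sum\kappa_iF_i(z)$. The forms $F_i(0)$ are closed, and their classes in $H^2(L;\fg)$ are linearly independent.
\end{lemma}

\begin{proof}
The Bianchi identity modulo $\fm I$ shows that they are closed. Suppose $\sum c_iF_i(0)=d\eta$ with $c\ne0$. Let $I'\supseteq\fm I$ be the kernel of the functional on $I$ taking $\kappa_i$ to $c_i$, and let $\kappa\in I$ have value $1$. Then $A-\kappa\eta$ is flat modulo $I'$. Its holonomy defines a section of the ring homomorphism $\C[[z]]/I'\to\C[[z]]/I$. Since $I\subseteq\fm^2$, the section is surjective on cotangent spaces, hence surjective. This forces $I'=I$, a contradiction.
\end{proof}

On a closed oriented $3$-manifold $Y$, put
\[
 \CS(A)=\int_Y\tr\bigl(A\wedge dA+\tfrac23A\wedge A\wedge A\bigr).
\]
Its first variation is $2\int_Y\tr(\dot A\wedge F)$, and it is invariant under our gauge transformations. We will use the following consequence:
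\begin{equation}\label{eq:square}
 \text{if $A,A'$ are flat and gauge equivalent modulo $I$, then }\CS(A)\equiv\CS(A')\bmod I^2.
\end{equation}

\subsection{Algebraic potentials}

Choose a finite presentation of $\pi_1Y$ whose $s$ generators include the basis loops. Choose relators whose abelianizations form a rational basis for the span of all the abelianized relators. The vanishing of their traceless parts defines a conjugation-invariant subscheme of $G^s$ containing $\Hom(\pi_1Y,G)$. It is smooth at the trivial representation, with \'etale coordinates $z$. Let $U$ be a smooth invariant affine neighborhood of this point in that subscheme. Such a neighborhood exists because invariant functions separate disjoint closed invariant sets. We regard regular functions on $U$ as power series in $z$.

\begin{proposition}\label{prop:three}
There is a $G$-invariant regular function $W$ on $U$ such that $W\equiv\CS(A)$ modulo $I_Y^2$ for every universal connection $A$. It satisfies $W\in\fm^3$ and $(\nabla W)=I_Y$.
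\end{proposition}

\begin{proof}
Let $Z\subseteq U$ be the representation scheme, with ideal $I$, and let $R=\varprojlim\cO(U)/I^m$. The universal representation defines a bundle over $Y\times Z$ with a flat connection along $Y$. The bundle lifts successively over the rings $\cO(U)/I^m$, with transition functions smooth along $Y$: the obstructions lie in the second cohomology of fine sheaves on $Y$. Using partitions of unity, lift the connection and extend it to a connection in all directions of $Y\times\operatorname{Spf}R$. Let $\mathbb F$ be its curvature. Integration over $Y$ gives a closed form
\[
 \alpha=\int_Y\tr(\mathbb F\wedge\mathbb F)\in\Omega^1_U\otimes R .
\]
Each term of the integrand contains the component of $\mathbb F$ along $Y$, so the coefficients of $\alpha$ lie in $IR$.

By Hartshorne's comparison theorem \cite[Theorem IV.1.1]{H}, the complex $\Omega^*_U\otimes R$ computes $H^*(Z(\C);\C)$. The isomorphism is induced by passage to the completed analytic de Rham complex, which resolves the constant sheaf. Local primitives of $\alpha$ in the latter complex are locally constant on $Z(\C)$. They can be normalized to vanish there, and then they glue. Hence $\alpha$ has a primitive in $R$.

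Over $\C[[z]]$ the bundle is trivial, and the component of its connection along $Y$ is a universal connection $A$. The transgression formula \cite{CS} gives $\alpha=\pm d\CS(A)$. So $\CS(A)$ comes from $R$, and is congruent modulo $I_Y^2$ to a regular function on $U$. By \eqref{eq:square}, its class modulo $I_Y^2$ is independent of $A$, and in particular is $G$-invariant. The Reynolds operator now gives an invariant representative $W$.

In the notation of Lemma~\ref{lem:curvature},
\[
 \partial_jW\equiv2\sum_i\kappa_i\int_Y\tr\bigl(\partial_jA(0)\wedge F_i(0)\bigr)\pmod{\fm I_Y}.
\]
The forms $\partial_jA(0)$ represent a basis of $H^1(Y;\fg)$. By the lemma and Poincar\'e duality, the matrix of integrals has rank $r$. Nakayama's lemma gives $(\nabla W)=I_Y$. Since $W(0)=0$ and $I_Y\subseteq\fm^2$, we have $W\in\fm^3$.
\end{proof}

\begin{proposition}\label{prop:four}
Let $X$ be a compact connected oriented smooth $4$-manifold with zero rational intersection form. Join its boundary components to the basepoint by paths, and let $W(z)$ be the sum of their potentials, in separate variables. Suppose that some of their basis loops form a basis of $H_1(X;\Q)$, with coordinates $u$. Then there is a formal map $z=\Phi(u)$, whose components for these loops are $u$, which induces restriction of representations modulo $I_X$ and satisfies
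\[
 W\circ\Phi=0,\qquad \bigl((\nabla W)\circ\Phi\bigr)=I_X .
\]
\end{proposition}

Since $I_X\subseteq\fm^2$, the linear part of $\Phi$ is given by the map on first homology.

\begin{proof}
Start with any lift $\Phi$ of the restriction map. Let $A$ and $A_\partial$ be universal connections on $X$ and on its boundary components. Then $A|_{\partial X}$ and $A_\partial\circ\Phi$ are flat and gauge equivalent modulo $I=I_X$. By \eqref{eq:square} and Stokes' theorem,
\[
 W\circ\Phi\equiv\int_X\tr(F\wedge F)\equiv0\pmod{I^2}.
\]

Put $g_j=(\partial_jW)\circ\Phi\in I$. Suppose the $g_j$ do not generate $I$. Then they lie in an ideal $I'$ of codimension one in $I$ containing $\fm I$. Modulo $I'$, the connection $A_\partial\circ\Phi$ is flat. After a gauge transformation it differs from $A|_{\partial X}$ by $\kappa\eta$, where $\kappa$ spans $I/I'$. So a nontrivial linear combination of the forms $F_i(0)$ is exact on $\partial X$. Vanishing of the intersection form means that $H^2(X;\fg)\to H^2(\partial X;\fg)$ is injective, and this contradicts Lemma~\ref{lem:curvature}.

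Thus $W\circ\Phi=g^TBg$ for a matrix $B$ of power series. For a matrix $C$, Taylor's formula gives
\[
 W(\Phi+Cg)=g^T\bigl(B+C+C^TK(u,Cg)\,C\bigr)g,
\]
where $K$ has no constant term because $W\in\fm^3$. Solve $C=-B-C^TK(u,Cg)C$ by $\fm$-adic iteration, and replace $\Phi$ by $\Phi+Cg$. This changes $\Phi$ by elements of $I$ and the $g_j$ by elements of $\fm I$. A change of the parameters $u$, congruent to the identity modulo $I$, restores the prescribed components.
\end{proof}

\subsection{Reduction to a finite field}

Apply this to the manifolds $Y_h$, with coordinates $z_h$ and potentials $W_h$. Each coordinate inherits the weight of its loop, and is an input or an output accordingly. The weight of a monomial is the sum of the weights of its factors. Note that a monomial with two or more factors is heavier than any variable.

Include $x_h$ among the generators of $\pi_1Y_h$. Let $\rho_h(z_h)\in\SL_n$ be its matrix on $U$, and let $\fa_h$ be the ideal generated by the entries of $\rho_h-1$. Let $w_i$ be the word of $\gamma_i$.

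\begin{proposition}\label{prop:data}
The series $W_h$ and $\rho_h$ can be specialized to a finite field $k$, of characteristic $p$ as large as desired, so that the following hold.
\begin{enumerate}
\item[(S)] $W_h$ is invariant and $\rho_h$ is equivariant under conjugation by $\SL_n(\Z)$.
\item[(V)] At each vertex $v$, for every output variable $y$ there is a series $\varphi_y$ in the input variables, all of whose monomials are heavier than $y$. If $\fp$ is the ideal generated by all $y-\varphi_y$, then $W_v:=\sum_{h\text{ at }v}W_h$ lies in $\fp$. For each $\gamma_i$ at $v$, the entries of $w_i(\rho)-1$ lie in $\fp+(\nabla W_v)$.
\item[(E)] For each edge there are coordinates $(s,z)$ on $k[[z_+]]$, with $z$ identified with $z_-$, such that
\begin{gather*}
 W_+\equiv-W_-(z)+\textstyle\sum_cs_cq_c(z)\pmod{(s)^2},\\
 (s)+(\nabla W_+)=\fa_++(\nabla W_+),\qquad (q)+(\nabla W_-)=\fa_-+(\nabla W_-).
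\end{gather*}
Modulo $\fm^2$, the coordinates $s$ are the block of $x_+$ and the coordinates $z$ are the other blocks.
\end{enumerate}
\end{proposition}

\begin{proof}
Over $\C$, Proposition~\ref{prop:four} for $\widehat X_v$ gives (V). Here we use the basing paths of the meridians, and the fact that $w_i=1$ in $\pi_1\widehat X_v$. For an edge write $z_+=(\xi,u)$, where $\xi$ is the block of $x_+$. The proposition for $C_e$ gives $\chi(u)\equiv0$ and $\psi(u)\equiv u$ modulo $\fm^2$ with
\begin{equation}\label{eq:edge}
\begin{gathered}
 W_+(\chi,u)+W_-(\psi)=0,\\
 (\chi)\subseteq\bigl(\nabla W_+(\chi,u),\nabla W_-(\psi)\bigr)=\bigl(\rho_-(\psi)-1,\nabla W_-(\psi)\bigr).
\end{gathered}
\end{equation}
Indeed, both ideals on the right are $I_{C_e}$, and $x_+$ is trivial in $\pi_1C_e$.

Introduce unknown coefficients for all the ideal memberships. For each vertex and each edge we then have a finite system of polynomial equations, whose unknowns are these coefficients and maps to the affine varieties $U$. Artin's theorem \cite[Theorem 1.10]{Ar} replaces a formal solution of such a system by a solution in algebraic power series, with the same terms of order at most one. Finitely many algebraic power series lie in a common \'etale neighborhood of the origin. By the implicit function theorem, all their coefficients lie in a finitely generated subring of $\C$. Invert the primes below any given bound in this ring, and reduce modulo a maximal ideal. This preserves (S), (V) and \eqref{eq:edge}.

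Now put $s=\xi-\chi(u)$ and $z=\psi(u)$. The first equation in \eqref{eq:edge} gives the expansion of $W_+$. The restriction of $(\nabla W_+)$ to $s=0$ is $(q)+(\nabla W_-)$, so \eqref{eq:edge} gives the identity for $\fa_-$. It also gives $(\chi)\subseteq(\nabla W_+(\chi,u))$, whence $(\xi)\subseteq(s)+(\nabla W_+)$. Conversely, modulo $(\xi)+(\nabla W_+)$ the entries of $\nabla W_+(\chi,u)$ lie in $\fm\cdot(\chi)$, so $\chi$ vanishes there by Nakayama's lemma. Finally $\fa_+=(\xi)$, since $\xi$ is the traceless part of $\rho_+$, $\det\rho_+=1$, and we may take $p>n$.
\end{proof}

\section{Construction of the selection}\label{sec:selection}

Fix the data of Proposition~\ref{prop:data}. Take $p$ larger than $n+1$ and than the absolute values of all coefficients in the reduced Magnus expansions of the $w_i$.

\subsection{Filtered Koszul complexes}

Let $\Omega_h$ be the algebra of differential forms over $k[z_h]$ modulo the $p$th powers of the variables. It is finite-dimensional. The exterior derivative $d$, partial derivatives, and pullbacks by formal maps fixing the origin are all defined on such algebras. Give $\Omega_h$ the differential
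\[
 D=dW_h\wedge{}\,\cdot\,,
\]
and let $H_h$ be its homology. Cycles and boundaries will always refer to $D$. Note that $dD=-Dd$, and that the wedge product of a cycle and a boundary is zero. If $\iota_j$ is contraction with a coordinate vector field, then
\begin{equation}\label{eq:homotopy}
 \iota_jD+D\iota_j=\partial_jW_h .
\end{equation}
Thus $H_h$ is a module over $k[[z_h]]/(\nabla W_h)$.

Give $dy$ the same weight as $y$, and put
\[
 o_h=\bigwedge_{y\text{ an output}}y^{p-1}dy\in\Omega_h .
\]
The \emph{level} of a monomial form is its weight minus the weight of $o_h$. Since the weights of the blocks are rationally independent, a monomial of level zero contains no inputs and contains each output to the maximal extent. So $o_h$ spans the forms of level zero. The forms of positive level span a subcomplex $\Omega_h^>$; let $H_h^>\subseteq H_h$ be the image of its homology. A form has level at least $t$ if all its monomials do. A linear functional has level at least $t$ if it vanishes on all monomials of level greater than $-t$.

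At a vertex $v$, consider the complex $\bigotimes_{h\text{ at }v}\Omega_h$ with differential $dW_v\wedge{}\,\cdot\,$, and the form
\[
 \delta_v=\bigwedge_{y\text{ an output}}(y-\varphi_y)^{p-1}\,d(y-\varphi_y).
\]
It is annihilated by every $y-\varphi_y$ and every $d(y-\varphi_y)$. By (V) it is a cycle, and
\begin{equation}\label{eq:leading}
 \delta_v=\bigotimes_ho_h+(\text{terms of total level at least }\varepsilon),
\end{equation}
for some $\varepsilon>0$ independent of $v$. By (V) and \eqref{eq:homotopy}, its class in $\bigotimes_hH_h$ satisfies
\begin{equation}\label{eq:word}
 \bigl(w_i(\rho)-1\bigr)[\delta_v]=0
\end{equation}
entrywise, for every loop $\gamma_i$ at $v$.

For an edge, let $j\colon\Omega_+\to\Omega_-$ be the pullback to $s=0$ in the coordinates of (E). It satisfies $jD=-Dj$ and does not decrease weights. Define
\[
 \langle a,b\rangle=\langle b,a\rangle=\int ja\wedge b\qquad(a\in\Omega_+,\ b\in\Omega_-),
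\]
where $\int$ is the coefficient of the monomial of greatest weight in $\Omega_-$. On forms of pure degree, $\langle Da,b\rangle=\pm\langle a,Db\rangle$, so the pairing descends to homology. The outputs of $+$ and of $-$ partition the variables $z_-$. Hence $\langle o_+,o_-\rangle=\pm1$, and two monomials pair to zero if the sum of their levels is positive. Moreover
\begin{equation}\label{eq:kills}
 \langle\fa_+H_+,H_-\rangle=0=\langle H_+,\fa_-H_-\rangle .
\end{equation}
This follows from (E): we have $j(s_c)=0$, and $q_c\,ja=j\bigl((\partial W_+/\partial s_c)\,a\bigr)$ is a boundary for every cycle $a$.

\begin{lemma}\label{lem:vacuum}
For each half-edge $h$ there is a cycle $a_h\in o_h+\Omega_h^>$.
\end{lemma}

\begin{proof}
Suppose we have forms $a_h\in o_h+\Omega^>_h$ of pure degree, such that every $Da_h$ has level at least $t>0$. Initially we may take $a_h=o_h$. The functional
\begin{equation}\label{eq:functional}
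 \beta_h=\pm\langle\,\cdot\,,a_{\bar h}\rangle,\qquad\text{with the sign chosen so that }\beta_h(o_h)=1,
\end{equation}
has level at least $0$, and $\beta_h\circ D$ has level at least $t$.

For $h$ at $v$, define $a'_h\in\Omega_h$ by applying $\beta_{h'}$ to every other factor of $\delta_v$. By \eqref{eq:leading}, $a'_h\in o_h+\Omega_h^>$. Since $\delta_v$ is a cycle, $Da'_h$ is a signed sum of such contractions in which one $\beta_{h'}$ is replaced by $\beta_{h'}\circ D$. The latter functional vanishes on $o_{h'}$, so the first term of \eqref{eq:leading} does not contribute. Therefore $Da_h'$ has level at least $t+\varepsilon$. Levels are bounded, so finitely many repetitions give cycles.
\end{proof}

Fix these cycles, and use the same notation for their classes. The functional $\beta_h$ of \eqref{eq:functional} is now defined on $H_h$. It vanishes on $H_h^>+\fa_hH_h$ and takes the value $1$ on $a_h$.

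\begin{lemma}\label{lem:product}
For each $h$ at $v$, let $\theta_h$ be a functional on $H_h$ vanishing on $H_h^>$. Then
\[
 \Bigl(\bigotimes_h\theta_h\Bigr)[\delta_v]=\prod_h\theta_h(a_h).
\]
\end{lemma}

\begin{proof}
Extend $\theta_h$ from the cycles to a functional on $\Omega_h$ vanishing on $\Omega_h^>$. The tensor product of these extensions vanishes on boundaries and on terms of positive total level. Now use \eqref{eq:leading} and the equality $\theta_h(o_h)=\theta_h(a_h)$.
\end{proof}

\subsection{Robust half-edges}

\begin{definition}
A half-edge $h$ is \emph{robust} if $\fa_h\,a_h\not\subseteq\fa_hH_h^>+\fa_h^2H_h$.
\end{definition}

\begin{proposition}\label{prop:dichotomy}
Every edge has a robust half-edge.
\end{proposition}

\begin{proof}
Suppose neither half-edge is robust. By (E), the ideals $\fa_+$ and $\fa_-$ act on homology as $(s)$ and $(q)$. Apply the assumption to $s_1a_+$ and $q_1a_-$. It gives cycles $f_c\in\Omega_+$ and $g_c\in\Omega_-$, and forms $\sigma,\tau$, with
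\begin{equation}\label{eq:relations}
 \sum_cs_cf_c=dW_+\wedge\sigma,\qquad\sum_cq_cg_c=dW_-\wedge\tau .
\end{equation}
Modulo $H_\pm^>+\fa_\pm H_\pm$, the classes of $f_1$ and $g_1$ are $a_+$ and $a_-$, and the other classes are zero. By \eqref{eq:kills} and comparison of levels,
\begin{equation}\label{eq:one}
 \sum_c\langle f_c,g_c\rangle=\langle a_+,a_-\rangle=\pm1 .
\end{equation}

We compute this sum in a second way. Put $\sigma_0=j\sigma$, and use the first equation in \eqref{eq:relations} three times. Applying $j$ shows that $\sigma_0$ is a cycle. Contracting with $\partial/\partial s_c$ and then applying $j$ shows that $q_c\sigma_0$ is a boundary. Differentiating the coefficients with respect to $s_c$ and then applying $j$ gives
\[
 jf_c=dq_c\wedge\sigma_0+(\text{a boundary}).
\]
The exterior derivative of the second equation gives
\[
 \sum_cdq_c\wedge g_c=-\sum_cq_c\,dg_c+(\text{a boundary}).
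\]
Let $\sigma_0'$ be $\sigma_0$ with the sign of its odd-degree part reversed. Then
\[
 \sum_c\langle f_c,g_c\rangle=\int\sigma_0'\wedge\sum_cdq_c\wedge g_c=-\sum_c\int q_c\sigma_0'\wedge dg_c .
\]
Each $q_c\sigma_0'$ is a boundary and each $dg_c$ is a cycle. So the sum is zero, contradicting \eqref{eq:one}.
\end{proof}

\begin{lemma}\label{lem:witness}
Let $h$ be robust and $u\in\mathfrak{sl}_n(k)$. There is a functional $\theta$ on $H_h$ which vanishes on $\fa_hH_h^>+\fa_h^2H_h$ and satisfies $\theta\bigl((\rho_h-1)a_h\bigr)=u$ entrywise.
\end{lemma}

\begin{proof}
The matrices obtained from such functionals form a $k$-vector space, which is nonzero by robustness. They are traceless, since $\det\rho_h=1$ implies $\tr(\rho_h-1)\in\fa_h^2$. By (S), the group $\SL_n(\Z)$ acts on $H_h$, preserving $\fa_h$ and $H_h^>$. It preserves $a_h$ up to a scalar modulo $H_h^>$, because the forms of level zero span a line. The space of matrices is therefore invariant under conjugation by $\SL_n(\Z/p)$. The adjoint representation of this group is absolutely irreducible for our $p$, so the space is all of $\mathfrak{sl}_n(k)$.
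\end{proof}

\begin{proof}[Proof of necessity in Theorem~\ref{thm:main}]
By Proposition~\ref{prop:dichotomy} there is a selection $S$ consisting of robust half-edges. Suppose that the word $w$ of one of the loops at a vertex $v$ is nontrivial in $M_S(v)$. Take $J$ and $P$ from Lemma~\ref{lem:magnus}, and let $X_{h_1}\cdots X_{h_m}$ occur in $P$ with coefficient $c\neq0$. Since $m<n$, we can set $u_{h_i}$ equal to the matrix unit $e_{i,i+1}$. Then
\[
 P(u)=c\,e_{1,m+1},
\]
which is nonzero by the choice of $p$.

For $h\in J$ let $\theta_h$ be given by Lemma~\ref{lem:witness} for the matrix $u_h$. For the other half-edges at $v$, let $\theta_h=\beta_h$. The functional $\Theta=\bigotimes_h\theta_h$ annihilates multiples of $\fa_h$ for $h\notin J$, and multiples of $\fa_h^2$ for $h\in J$. Modulo these ideals, $w(\rho)-1$ is the value of $P$ at $X_h=\rho_h-1$. So \eqref{eq:word} gives
\[
 \Theta\bigl(P(\rho-1)[\delta_v]\bigr)=0 .
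\]
Each entry of $P(\rho-1)$ is a linear combination of products $\prod_{h\in J}r_h$, where $r_h$ is an entry of $\rho_h-1$. The functionals $\theta_h(r_h\,\cdot\,)$ vanish on $H_h^>$, so Lemma~\ref{lem:product} evaluates $\Theta$ on the corresponding term as $\prod_{h\in J}\theta_h(r_ha_h)$. The left side of the last equation is therefore $P(u)\neq0$. This contradiction shows that every loop is trivial in the Milnor group of the selected meridians.
\end{proof}

\end{document}
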